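\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\ep}{\epsilon}
\newcommand{\sk}{\mathsf s}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Tr}{\operatorname{Tr}}

\title[Limit law for cover times]{Limit law for the cover time of a compact surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be any closed Riemannian surface, of area $A$, and let $\CC^*_{\ep,M}$ be the first time at which the Brownian path is $\ep$-dense in $M$. We show that
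\[
\sqrt{\CC^*_{\ep,M}}-\sqrt{\frac{2A}{\pi}}\Big(\log\ep^{-1}-\frac14\log\log\ep^{-1}\Big)
\]
converges in law to a randomly shifted Gumbel variable, as conjectured by Belius, Rosen and Zeitouni. The shift is given, up to a universal constant, by the logarithm of the critical Liouville mass of the zero-average free field on $M$. We also find the scaling limit of the uncovered set and the exact right tail of the limit law.
\end{abstract}
\maketitle

\section{Introduction}
In this paper a \emph{surface} is a smooth, compact, connected Riemannian $2$-manifold $M$ with no boundary. We write $d$ for its distance, $v$ for its area measure, and $A=v(M)$. Run Brownian motion $X$, with generator $\frac12\Delta$, from a point $x_0\in M$. The $\ep$-cover time is
\[
\CC^*_{\ep,M}=\inf\{t:\ d(x,X[0,t])\le\ep\ \text{ for all }x\in M\}.
\]
Put
\begin{equation}\label{eq-Theta}
L=\log\ep^{-1},\qquad a_L=2L-\tfrac12\log L,\qquad
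\Theta_L=\sqrt{2\pi\,\CC^*_{\ep,M}/A}-a_L .
\end{equation}
Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} proved that $\Theta_L=o(L)$ on every surface, and Belius and Kistler \cite{BK} proved that $\Theta_L=o(\log L)$ on the flat torus. Two results reach the scale of the fluctuations.
\begin{itemize}
\item[(S)] (Belius, Rosen and Zeitouni \cite[Theorem 1.1]{BRZ}.) On the round unit sphere, $\Theta_L$ is tight as $L\to\infty$.
\item[(T)] (Dembo, Rosen and Zeitouni \cite[Theorem 1.1]{DRZ2}.) On the flat square torus of unit area, $\Theta_L$ converges in law as $L\to\infty$.
\end{itemize}
The limit in (T) is a randomly shifted Gumbel law, and \cite[Section 1.4]{BRZ} conjectures a limit of this kind on every surface. The proofs of (S) and (T) both use symmetry. Convergence is left open in \cite{DRZ2} even for the sphere, and on a general surface neither tightness nor the $\log L$ term in $a_L$ appears to have been known.

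\subsection{Convergence of the cover time}
Let $G$ be the Green function of $M$, normalized by $-\Delta G(x,\cdot)=2\pi(\delta_x-1/A)$ and $\int G(x,\cdot)\,dv=0$. Near the diagonal,
\begin{equation}\label{eq-Robin}
G(x,y)=-\log d(x,y)+\rho_M(x)+o(1).
\end{equation}
Let $h$ be the centered Gaussian field with covariance $G$. Let $Z$ be its critical Liouville measure, formally $e^{2h}dv$, in the derivative normalization \eqref{eq-Z}. Almost surely $0<Z(M)<\infty$. Our main result proves the conjecture and identifies the shift.

\begin{theorem}\label{theo-main}
There is a universal constant $\kappa\in(0,\infty)$ such that, for every surface $M$, every $x_0\in M$ and every $z\in\mathbb R$,
\[
\lim_{L\to\infty}\PP(\Theta_L\le z)=\E\exp\big(-\kappa e^{-2z}Z(M)\big).
\]
\end{theorem}

Thus the variable in the abstract converges in law to $\sqrt{A/8\pi}\,\big(\mathsf G+\log(\kappa Z(M))\big)$, where $\mathsf G$ is standard Gumbel and independent of $Z$.

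The proof describes the whole uncovered set. Put
\begin{equation}\label{eq-U}
t(a)=Aa^2/2\pi,\qquad U_L(z)=\{x\in M:\ d(x,X[0,t(a_L+z)])>\ep\},
\end{equation}
so that $\{\Theta_L\le z\}=\{U_L(z)=\emptyset\}$. The closed subsets of $M$ form a compact space in the Hausdorff topology, with $\emptyset$ as an isolated point. Given $Z$, let $\mathcal P$ be a Poisson process on $M\times\mathbb R$ of intensity $2\kappa Z(dx)e^{-2s}ds$, and set $U(z)=\{x:(x,s)\in\mathcal P\text{ for some }s>z\}$.

\begin{theorem}\label{theo-set}
For every $M$ and $x_0$, the finite-dimensional distributions of $(\overline{U_L(z)})_{z\in\mathbb R}$ converge to those of $(U(z))_{z\in\mathbb R}$. Moreover, $(\Theta_L,X_{\CC^*_{\ep,M}})$ converges in law to a pair $(\Theta,X^*)$ with
\[
\PP(\Theta\le z,\ X^*\in dx)=\E\Big[e^{-\kappa e^{-2z}Z(M)}\,\frac{Z(dx)}{Z(M)}\Big].
\]
\end{theorem}

On the sphere, \cite[Theorem 1.2]{BRZ} places the right tail of $\Theta_L$ between multiples of $e^{-2z\mp C\sqrt z}$, and the true order is predicted there to be $ze^{-2z}$. We obtain the exact asymptotics on every surface.

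\begin{corollary}\label{cor-tail}
As $z\to\infty$,
\[
\lim_{L\to\infty}\PP(\Theta_L>z)\sim\kappa\,ze^{-2z}\int_Me^{2\rho_M}\,dv .
\]
\end{corollary}

\subsection{Methods and limitations}
We prove a transfer principle. Along a suitable subsequence of any sequence $L\to\infty$, the uncovered sets of \emph{all} surfaces converge to Cox processes with one common constant $\kappa$ (Proposition \ref{prop-transfer}). There are three ingredients.

The first is a decoupling of the excursions of $X$ in a family of disjoint discs. If the chain of excursions is allowed to break into a few cycles, Wick's formula writes its law exactly as a Gaussian mixture of product measures. The discs then become conditionally independent given a copy of $h$. The geometry of $M$ enters only through $h$, while a universal function $u_\ell$ describes what happens inside a disc.

The second is a law of large numbers for critical chaos, uniform over measurable test functions. It expresses the sum of $u_\ell$ over many small discs as a deterministic multiple of $Z$. No asymptotic formula for $u_\ell$ is needed.

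The third is to place the discs at random rather than to tile $M$. They see only an independent thinning of the uncovered set, but that thinning determines its law.

The only facts about cover times that we import are the statements (S) and (T). Tightness on all surfaces, and the form of all subsequential limits, use (S) alone. We invoke (T) once, to show that $\kappa$ does not depend on the subsequence. The method gives neither the value of $\kappa$ nor a rate of convergence.

\subsection{Background}
Limit laws for the cover time of the binary tree were proved in \cite{CLS,DRZ1}. Louidor and Saglietti \cite{LS} treated random walk in wired planar domains, including the last visited vertex, and Zhou \cite{Zh} treated the discrete torus. Both express the shift through the critical chaos of a zero-average field, so our theorems have the same form as theirs.

Several of our tools adapt earlier ideas. The use of a total excursion count as a clock is taken from \cite{DRZ1,DRZ2}. Conditioning at a large fixed scale is standard for log-correlated fields \cite{BDZ}, and Biskup and Louidor \cite{BL} identified the limiting intensity for the free field through its Markov property. Our Wick identity is a version, with a fixed number of excursions, of the Symanzik--Dynkin--Le Jan correspondence between loops and Gaussian fields; see \cite{LJ,We}. Proposition \ref{prop-lln} is an analogue of results for branching random walk in \cite{AS,Ma}, and its proof uses the truncated second moment method of \cite{Be,Po}.

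\subsection{Open problems}
We do not prove that $\E\Theta_L$ converges, which would require tail bounds uniform in $L$. It would also be natural to treat reflecting Brownian motion on a surface with boundary, and to find the value of $\kappa$.

\subsection{Structure of the paper}
Section \ref{sec-not} sets up the local objects. Section \ref{sec-transfer} states Propositions \ref{prop-dec} and \ref{prop-lln} and deduces Theorem \ref{theo-main} from them. The first proposition is proved in Sections \ref{sec-dec} and \ref{sec-clock}, and the second in Section \ref{sec-lln}. Sections \ref{sec-set} and \ref{sec-tail} prove Theorem \ref{theo-set} and Corollary \ref{cor-tail}.

\subsection{Index of notation}\mbox{}

\begin{center}
\begin{tabular}{ll@{\qquad}ll}
$a_L,\ \Theta_L$ & \eqref{eq-Theta} & $\Pi_\psi,\ u_\ell$ & \eqref{eq-u}\\
$t(a),\ U_L(z)$ & \eqref{eq-U} & $\Phi_k$ & \eqref{eq-Phi}\\
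$Y_s,\ Z^\zeta,\ Z$ & \eqref{eq-Z} & $V,\ \FF_C,\ [F]_k$ & \eqref{eq-V}, \eqref{eq-br}\\
$Q_0,\ g,\ \sk$ & Section \ref{sec-pieces} & $J,\ B_I,\ \nu,\ \delta$ & \eqref{eq-delta}
\end{tabular}
\end{center}

\section{Isothermal coordinates and notation}\label{sec-not}
All charts $\zeta$ are isothermal: the metric reads $e^{2\omega}|d\zeta|^2$, so $X$ is locally a time-changed planar Brownian motion. A chart is \emph{$\eta$-flat} if $|\omega|\le\eta$. For each $\eta>0$ such charts cover $M$. Inside a chart we identify points with their coordinates and write $dx$ for Lebesgue measure. Constants $c,C$ may vary between occurrences, and $o_P(1)$ denotes a term tending to $0$ in probability.

\subsection{The critical measure}
On a small disc in a chart, the law of $h$ is equivalent to that of a planar Dirichlet free field on a larger disc. This is a standard consequence of the Markov property and the Cameron--Martin theorem. Let $h_s(x)$ be the average of $h$ over the coordinate circle of radius $e^{-s}$ about $x$, and define
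\begin{equation}\label{eq-Z}
Y_s(x)=2s-h_s(x),\qquad Z^\zeta(dx)=\lim_{k\to\infty}Y_k(x)e^{2k-2Y_k(x)}dx,\qquad Z=e^{4\omega}Z^\zeta .
\end{equation}
By \cite[Theorem 1.1]{Po}, the limit exists vaguely in probability and is, up to a deterministic smooth density, the critical measure of \cite{DRSV1,DRSV2}. By those papers it is locally finite, it charges every open set, and it obeys the coordinate change rule $Z^{\zeta'}=|d\zeta'/d\zeta|^4Z^\zeta$. Hence $Z$ does not depend on the chart.

\subsection{Pieces}\label{sec-pieces}
In the unit disc $\D$ let
\[
K_0=\{|w|\le e^{-1}\},\qquad \Sigma_0=\partial K_0,\qquad B_0=\{|w|\le e^{-2}\}.
\]
Let $\sigma_0$ be the uniform probability on $\Sigma_0$. We regard functions on any circle as functions of the angle. Start planar Brownian motion from $\sigma_0$ and stop it at its \emph{last} visit to $K_0$ before it leaves $\D$. The resulting path $\gamma$, up to time change, is a \emph{piece}. We write $Q_0$ for its law and $x(\gamma),y(\gamma)$ for its endpoints. Three classical facts will be used.
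\begin{itemize}
\item[(P1)] From $w\in K_0$, the last visited point has density $G_\D(w,\cdot)$ with respect to $\sigma_0$, where $G_\D(w,y)=\log\frac{|1-w\bar y|}{|w-y|}$. So the endpoints have joint density $g=G_\D|_{\Sigma_0\times\Sigma_0}\ge c>0$. This symmetric Markov kernel has Fourier multipliers $(1-e^{-2|m|})/(2|m|)$.
\item[(P2)] $Q_0$ is invariant under time reversal.
\item[(P3)] The angle from $y(\gamma)$ to the exit point from $\D$ is independent of $\gamma$. It has a smooth density $\sk$, with multipliers $m/\sinh m$. We also write $\sk$ for convolution with this density.
\end{itemize}
Here (P1) is the last exit formula \cite[Section 8.2]{MP}, since $\sigma_0$ is the equilibrium measure of $K_0$. For (P2) and (P3), use the skew product. By excursion theory, a linear Brownian motion up to its last zero before hitting $1$ is reversible. By Williams' decomposition, the rest of it is an independent three-dimensional Bessel process run up to level $1$, whose duration $\tau$ satisfies $\E e^{-m^2\tau/2}=m/\sinh m$.

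Uniformly in $w\in B_0$ and in the endpoints, as $\ell\to\infty$,
\begin{equation}\label{eq-hit}
Q_0\big(\operatorname{dist}(w,\gamma)\le e^{-\ell}\big)=\frac1{\ell+O(1)},\qquad
Q_0\big(\operatorname{dist}(w,\gamma)\le e^{-\ell}\mid x,y\big)\le\frac C\ell .
\end{equation}
The first formula is optional stopping for $G_\D(\cdot,w)$, whose $\sigma_0$-mean is $1$. The same argument gives the bound $C/\ell$ from a fixed $x$. By (P1) and the strong Markov property, conditioning on $y$ costs at most a factor $\sup_{|w'-w|\le e^{-\ell}}G_\D(w',y)/g(x,y)\le C$.

\subsection{The local model}
For $\psi\in C(\Sigma_0)$, let $\Pi_\psi$ be the Poisson process of pieces with intensity $\frac12\psi_+(x(\gamma))\psi_+(y(\gamma))Q_0(d\gamma)$. It is stochastically increasing in $\psi$. For $\phi\in C(\Sigma_0)$ put
\begin{equation}\label{eq-u}
u_\ell(\phi)=\PP\big(\text{some }w\in B_0\text{ is at distance }>e^{-\ell}\text{ from every piece of }\Pi_{a_\ell+\phi}\big).
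\end{equation}
This function is decreasing in $\phi$ and does not involve $M$. For fixed constants $y\le y'$,
\begin{equation}\label{eq-sprinkle}
u_\ell(y')\ge\big(e^{-2(y'-y)}-o(1)\big)\,u_\ell(y)\qquad(\ell\to\infty).
\end{equation}
Indeed, $\Pi_{a_\ell+y'}$ is obtained from $\Pi_{a_\ell+y}$ by adding a Poisson number of independent pieces, of mean $(2(y'-y)+o(1))\ell$. By \eqref{eq-hit}, a chosen uncovered point survives them with probability $e^{-2(y'-y)}+o(1)$.

We shall evaluate $u_\ell$ at the smooth random functions
\begin{equation}\label{eq-Phi}
\Phi_k(x)=2k-\sk\big[h(x+e^{-k}e^{i\,\cdot})\big]\in C(\Sigma_0).
\end{equation}
Write $\bar\phi$ for the mean of $\phi$ and $\phi^\perp=\phi-\bar\phi$. The mean of $\Phi_k(x)$ is $Y_k(x)$. With $\|\cdot\|$ the supremum norm, set
\begin{equation}\label{eq-V}
V(\phi)=(1+|\bar\phi|)\,e^{-2\bar\phi+3\|\phi^\perp\|},\qquad
\FF_C=\{F\text{ measurable}:\ 0\le F\le 1\wedge CV\}.
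\end{equation}
Let $\chi$ be the convolution of $\sk$ with the Gaussian field of covariance $-\log|x-y|$ on the unit circle. It is a smooth Gaussian process with $\bar\chi=0$. Let $R$ be a three-dimensional Bessel process from $0$. For $F\in\FF_C$ define
\begin{equation}\label{eq-br}
\widetilde F(y)=\frac{e^{2y}\,\E F(y+\chi)}{1+|y|},\qquad [F]_k=\E\widetilde F(R_k).
\end{equation}
Both are bounded by $C\E e^{3\|\chi\|}$. For fixed $y,y'\in\mathbb R$, uniformly in $F\in\FF_C$ as $k\to\infty$,
\begin{equation}\label{eq-shift}
[F(\cdot+y)]_{k+y'}=e^{-2y}[F]_k+o(1),\qquad [F^2]_k=o(1).
\end{equation}
The first relation holds because the total variation distance between $R_{k+y'}+y$ and $R_k$ tends to $0$. The second holds because $V(R_k+\chi)\to0$ in probability.

\section{The uncovered set at a fixed time}\label{sec-transfer}
Let $0<\eta\le1/10$. A \emph{$(k,\eta)$-family} consists of discs $D_1,\dots,D_J\subset M$ with disjoint closures. Each $D_j$ is a coordinate disc of radius $e^{-k}$ and center $x_j$, compactly contained in a specified $\eta$-flat chart. The map $w_j=e^k(\zeta-\zeta(x_j))$ identifies $D_j$ with $\D$, and so defines $K_j,\Sigma_j,B_j,\sigma_j,Q_j$. Let $\nu$ be the average over $j$ of the uniform probabilities on $\partial D_j$. For $I\subset\{1,\dots,J\}$ put
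\begin{equation}\label{eq-delta}
\delta=\frac1J+\Var h(\nu),\qquad B_I=\bigcup_{j\in I}B_j,\qquad I'=\{j\in I:x_0\notin D_j\}.
\end{equation}
The proofs of the next two propositions are deferred.

\begin{proposition}[Decoupling]\label{prop-dec}
Fix a $(k,\eta)$-family, $I$ and $z$. With an absolute constant $C$, as $L\to\infty$,
\begin{align}
\PP(U_L(z)\cap B_I=\emptyset)&\le\E\prod_{j\in I'}\big(1-u_{L-k-\eta}(\Phi_k(x_j)+z+6\eta)\big)+\frac{C\delta}{\eta^2}+o(1),\label{eq-up}\\
\PP(U_L(z)\cap B_I=\emptyset)&\ge\E\prod_{j\in I}\big(1-u_{L-k+\eta}(\Phi_k(x_j)+z-6\eta)\big)-\frac{C\delta}{\eta^2}-o(1).\label{eq-low}
\end{align}
\end{proposition}

\begin{proposition}[Law of large numbers]\label{prop-lln}
Let $f$ be continuous with compact support in a chart $\zeta$, and let $C<\infty$. As $k\to\infty$, uniformly in $F\in\FF_C$,
\[
e^{2k}\int f(x)F(\Phi_k(x))\,dx=[F]_k\,Z^\zeta(f)+o_P(1).
\]
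\end{proposition}

\subsection{Random families of discs}
Fix $\eta$ and a continuous $f:M\to(0,1]$. Fix a finite partition of unity $(\vartheta_i)$ subordinate to $\eta$-flat charts with conformal factors $\omega_i$. Let $r=e^{-k}$ be small. Independently of $X$ and $h$, sample a Poisson process on $M$ of intensity $r^{-2}v$. Keep as centers the points that have no other point within distance $3r$. Independently for each center $x_j$, assign it the $i$th chart with probability $\vartheta_i(x_j)$, and put $j$ in $I$ with probability $f(x_j)$. This gives a random $(k,\eta)$-family; we set $\delta=\infty$ if it is empty. Write
\[
\lambda=e^{-9\pi},\qquad p=\pi e^{-4}\lambda,\qquad f^\pm=f\sum_i\vartheta_ie^{\pm2\omega_i}.
\]

\begin{lemma}\label{lem-random}
As $k\to\infty$ the following hold.
\begin{itemize}
\item[(a)] $\delta\to0$ in probability.
\item[(b)] For each closed $U\subset M$, both $\PP(U\cap B_I=\emptyset)$ and $\PP(U\cap\operatorname{int}B_I=\emptyset)$ tend to $\prod_{x\in U}(1-pf^+(x))$. The product is $0$ if $U$ is infinite.
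\item[(c)] Uniformly in $F\in\FF_C$, and also with $I'$ in place of $I$,
\[
\E\prod_{j\in I}\big(1-F(\Phi_k(x_j))\big)=\E\exp\big(-\lambda[F]_kZ(f^-)\big)+o(1).
\]
\end{itemize}
\end{lemma}

\begin{proof}
The centers have intensity $(\lambda+o(1))r^{-2}v$, uniformly on $M$. Partition $M$ into cells of diameter at most $r$, each within distance $6r$ of boundedly many others. A cell contains at most one center, and cells more than $6r$ apart are independent. Hence every function $\varphi$ of a center and its marks satisfies
\begin{equation}\label{eq-var}
\Var\sum_j\varphi(x_j)\le C\,\E\sum_j\varphi(x_j)^2 .
\end{equation}

(a) By \eqref{eq-var}, $Jr^2\to\lambda A$ and $\nu\to v/A$ weakly, in probability. When $Jr^2\ge\lambda A/2$, every ball of radius $s$ has $\nu$-mass at most $Cs$. So the logarithmic singularity of $G$ is uniformly integrable, and
\[
\Var h(\nu)=\iint G\,d\nu\,d\nu\to A^{-2}\iint G\,dv\,dv=0 .
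\]

(b) The discs are disjoint, so $\PP(x\in B_I)$ is the expected number of $j\in I$ with $x\in B_j$. This tends to $\pi e^{-4}\lambda f^+(x)$, and the same is true for the interior. For finitely many distinct points these events are independent once $k$ is large. This proves (b) for finite $U$. For infinite $U$, take large finite subsets and use $\min f^+>0$.

(c) Let $T_F=\sum_{j\in I}F(\Phi_k(x_j))$. By Proposition \ref{prop-lln} and \eqref{eq-Z},
\[
\E[T_F\mid h]=(\lambda+o(1))\sum_ie^{2k}\int f\vartheta_ie^{2\omega_i}F(\Phi_k(x))\,dx=\lambda[F]_kZ(f^-)+o_P(1).
\]
Applying this to $F^2$ and using \eqref{eq-shift} gives $\E[T_{F^2}\mid h]=o_P(1)$. By \eqref{eq-var}, $T_F=\E[T_F\mid h]+o_P(1)$. Since also $T_{F^2}=o_P(1)$, the product equals $e^{-T_F}+o_P(1)$, and omitting one factor changes it by $o_P(1)$. Bounded convergence gives (c).
\end{proof}

\subsection{From tightness to a tail bound}
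To apply Lemma \ref{lem-random}(c) to $u_\ell$, we need the following estimate.

\begin{lemma}\label{lem-tail}
There is $C_*<\infty$ such that $\limsup_{\ell\to\infty}u_\ell(\phi)<C_*V(\phi)$ for every $\phi\in C(\Sigma_0)$.
\end{lemma}

\begin{proof}
We have $u_\ell\le1$ and $u_\ell(\phi)\le u_\ell(\bar\phi-\|\phi^\perp\|)$. So it suffices to find $\Gamma$ such that $\limsup_\ell u_\ell(y)\le\Gamma ye^{-2y}$ for all large constants $y$.

Work on the sphere, with $f=1$ and $\eta=1/10$. By (S), there is $z$ with $\liminf_L\PP(U_L(z)=\emptyset)\ge1/2$. Suppose that for some $\Gamma$ the desired bound fails at $y=\sqrt k$ for arbitrarily large real $k$. For such $k$, \eqref{eq-sprinkle} and monotonicity show that, along a sequence $\ell\to\infty$ and for every $\phi$,
\[
\liminf u_\ell(\phi)\ge F_k(\phi):=\Gamma\sqrt k\,e^{-2\bar\phi-2\|\phi^\perp\|}\,\one_{\{\bar\phi\ge\sqrt k\}} .
\]
Note that $F_k\in\FF_\Gamma$, and that $[F_k]_k\to c\Gamma$ with $c=\E e^{-2\|\chi\|}\,\E[R_1^{-1};R_1\ge1]>0$. Average \eqref{eq-up} over the random family, with $L=\ell+k+\eta$. Fatou's lemma gives
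\[
\tfrac12\le\E\prod_{j\in I'}\big(1-F_k(\Phi_k(x_j)+z+6\eta)\big)+\E[1\wedge C\delta\eta^{-2}].
\]
Let $k\to\infty$. By Lemma \ref{lem-random} and \eqref{eq-shift},
\[
\tfrac12\le\E\exp\big(-\lambda c\Gamma e^{-2z-12\eta}Z(f^-)\big).
\]
Since $Z(f^-)>0$ almost surely, this is false for large $\Gamma$.
\end{proof}

\subsection{The transfer principle and the proof of Theorem \ref{theo-main}}

\begin{proposition}\label{prop-transfer}
Every sequence $L\to\infty$ has a subsequence, with an associated $\kappa\in(0,\infty)$, along which the following holds. For every $M$, $x_0$ and $z$, the set $\overline{U_L(z)}$ converges in law to the Cox process with intensity $\kappa e^{-2z}Z$.
\end{proposition}

\begin{proof}
Let $\hat u_\ell=u_\ell\wedge C_*V\in\FF_{C_*}$. By Lemma \ref{lem-tail}, for each $\phi$ we have $\hat u_\ell(\phi)=u_\ell(\phi)$ for all large $\ell$. So Proposition \ref{prop-dec} also holds with $\hat u$ in place of $u$.

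Choose the subsequence so that $c_k=\lim_L[\hat u_{L-k}]_k$ exists for every integer $k\ge1$. The $c_k$ are bounded. Below, $k\to\infty$ along integers for which $c_k$ converges, and we put $\kappa=(\lambda/p)\lim c_k$. None of these choices involves $M$, $x_0$ or $z$.

Now fix $M,x_0,z$, and let $U$ be the limit in law of $\overline{U_L(z)}$ along a further subsequence. Take the random families independent of $U$. Avoiding a closed set is an open condition in the Hausdorff topology, and avoiding an open set is a closed condition. Hence
\begin{align*}
\PP(U\cap B_I=\emptyset)&\le\liminf_L\PP(U_L(z)\cap B_I=\emptyset),\\
\PP(U\cap\operatorname{int}B_I=\emptyset)&\ge\limsup_L\PP(U_L(z)\cap B_I=\emptyset).
\end{align*}
In the first line use the random $(k-\eta,\eta)$-family and \eqref{eq-up}. In the second use the random $(k+\eta,\eta)$-family and \eqref{eq-low}. Both bounds then involve the same function $\hat u_{L-k}$. Lemma \ref{lem-random}(c) and \eqref{eq-shift} are uniform in $F$, so we may let $L\to\infty$ and then $k\to\infty$. Together with parts (a) and (b) of that lemma, this yields
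\[
\E e^{-p\kappa e^{-2z+12\eta}Z(f^-)}\le\E\prod_{x\in U}(1-pf^+(x))\le\E e^{-p\kappa e^{-2z-12\eta}Z(f^-)}.
\]
As $\eta\to0$, the functions $f^\pm$ tend to $f$ uniformly. Replacing $f$ by a multiple of itself, we get
\begin{equation}\label{eq-gen}
\E\prod_{x\in U}(1-sf(x))=\E\exp\big(-s\kappa e^{-2z}Z(f)\big),\qquad 0<s\le p,
\end{equation}
for every continuous $f:M\to(0,1]$.

Letting $s\to0$ shows that $U$ is almost surely finite. Both sides of \eqref{eq-gen} are analytic in the complex disc $|s-1|<1$, because $|1-sf|\le1$ and $\operatorname{Re}s>0$ there. So \eqref{eq-gen} holds at $s=1$. This identifies the generating functional of $U$ as that of the stated Cox process.

Finally, $\kappa=0$ would give $\PP(\Theta_L\le z)\to1$ for every $z$ on the sphere, contrary to (S).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-main}]
The empty set is isolated. So along a subsequence as in Proposition \ref{prop-transfer}, $\PP(\Theta_L\le z)\to\E\exp(-\kappa e^{-2z}Z(M))$ on every surface. The right side is strictly decreasing in $\kappa$. On the flat torus, (T) says that the limit law does not depend on the subsequence. Hence neither does $\kappa$, and Proposition \ref{prop-transfer} holds as $L\to\infty$ with no passage to a subsequence.
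\end{proof}

\section{Decoupling}\label{sec-dec}
This section proves Proposition \ref{prop-dec}. The family is fixed, and constants in Sections \ref{sec-chain}--\ref{sec-cycles} may depend on it. Let $D,K,\Sigma$ be the unions of the $D_j,K_j,\Sigma_j$, and let $\sigma=\sum_j\sigma_j$ and $Q=\sum_jQ_j$. Kernels and inner products refer to $\sigma$, which has mass $J$. The operators $g$ and $\sk$ act on each circle separately. For $\psi\in C(\Sigma)$ define $\Pi_\psi$ as before, using $Q$. Its restrictions to different discs are independent.

\subsection{The chain of pieces}\label{sec-chain}
Wait until $X$ is outside $D$. From then on, $X$ alternately enters $K$ and leaves $D$. The $i$th piece $\gamma_i$ runs from the $i$th entrance to $K$ until the last visit to $K$ before the next exit from $D$.

For $x'\in\partial D$, let $H(x',\cdot)$ be the density of the hitting position on $\Sigma$. It is smooth, and it is strictly positive because $M\setminus K$ is connected. Set $b=\sk H$, a smooth and strictly positive Markov kernel on $\Sigma$. By (P3), given $\gamma_1,\dots,\gamma_i$, the next piece has law
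\begin{equation}\label{eq-chain}
b\big(y(\gamma_i),x(\gamma)\big)\,Q(d\gamma).
\end{equation}

\begin{lemma}\label{lem-b}
The kernel $b$ is symmetric and positive semidefinite.
\end{lemma}

\begin{proof}
For smooth $f$ on $\Sigma$, let $f^M$ be its harmonic extension to $M\setminus K$. Let $f^D$ be its harmonic extension to $D\setminus K$ that vanishes on $\partial D$, continued by zero. On each annulus use the coordinate $s=1+\log|w_j|\in[0,1]$. The function $f^M-f^D$ is harmonic there, equals $0$ at $s=0$, and equals $Hf$ at $s=1$. Its Fourier modes are proportional to $\sinh(ms)/\sinh m$, so its $s$-derivative on $\Sigma$ is $\sk Hf=bf$. Green's formula gives
\[
2\pi\langle f_1,bf_2\rangle=\int_{M\setminus K}\big(\nabla f_1^D\cdot\nabla f_2^D-\nabla f_1^M\cdot\nabla f_2^M\big)\,dv .
\]
This is symmetric, and for $f_1=f_2$ it is nonnegative by Dirichlet's principle.
\end{proof}

The kernel $1/J$ is the projection onto constants. Therefore $b_0=b-1/J$ is smooth and positive semidefinite, with operator norm at most $1-J\min b<1$. Let $\xi$ be the smooth centered Gaussian process on $\Sigma$ with covariance $b_0$. Then
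\begin{equation}\label{eq-int}
\int\xi\,d\sigma=0,\qquad \E\big[(1+\|\xi\|_2^2)\,e^{\|\xi\|_2^2/2}\big]<\infty .
\end{equation}
Let $\widetilde\PP$ be the law of $\xi$ tilted by $\exp(\frac12\langle\xi,g\xi\rangle)$. It is Gaussian, with covariance $b_0(1-gb_0)^{-1}$.

\begin{lemma}\label{lem-gff}
Under $\widetilde\PP$, the vector $(\xi|_{\Sigma_j})_{j\le J}$ has the law of $(\Phi_k(x_j)-2k+h(\nu))_{j\le J}$.
\end{lemma}

\begin{proof}
The second process is $h(\nu)-\sk(h|_{\partial D})$. Both processes are centered Gaussian and have zero $\sigma$-integral. The multipliers of $g$ do not vanish, so it suffices to compare variances against $gf$, for smooth $f$ with $\int f\,d\sigma=0$.

The exit kernel from $\Sigma$ to $\partial D$ is $g\sk$. Hence $\langle gf,\sk(h|_{\partial D})\rangle=h(\mu)$, where $\mu$ is the balayage of $f\sigma$ onto $\partial D$. Let $\varphi=G(f\sigma)$, which is harmonic off $\Sigma$, and let $G_D$ be the Dirichlet Green function of $D$. The function $\varphi-G_D(f\sigma)$ is harmonic in $D$, with boundary values $H(\varphi|_\Sigma)$. Thus
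\[
\varphi=gf+gb\varphi\quad\text{on }\Sigma,
\]
and the mean-zero part of $\varphi|_\Sigma$ is $(1-gb_0)^{-1}gf$. Also, $G\mu$ and $\varphi-G_D(f\sigma)$ have the same Laplacian, so they differ by a constant. Since $\mu$ has total mass zero,
\[
\Var h(\mu)=\int\varphi\,d\mu=\langle f,gb\varphi\rangle=\langle gf,\,b_0(1-gb_0)^{-1}gf\rangle .\qedhere
\]
\end{proof}

\subsection{A Gaussian mixture}
Define a finite positive measure on $n$-tuples of pieces by
\begin{equation}\label{eq-mu}
\mu_n(d\gamma_1,\dots,d\gamma_n)=\frac1{(2n-1)!!}\sum_{\mathfrak m}\ \prod_{\{e,e'\}\in\mathfrak m}b(e,e')\ \prod_{i=1}^nQ(d\gamma_i),
\end{equation}
where $\mathfrak m$ runs over the perfect matchings of the $2n$ labelled endpoints. Let $\bar\mu_n$ be its normalization, and put $n(a)=\lfloor Ja^2/2\rfloor$.

\begin{lemma}\label{lem-mix}
A sample $\mathcal S$ from $\bar\mu_{n(a)}$ can be coupled with $\xi\sim\widetilde\PP$, and with processes $\Pi_{a+\xi\pm3\eta/2}$ that are Poisson given $\xi$, so that as $a\to\infty$
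\[
\PP\big(\Pi_{a+\xi-3\eta/2}\subset\mathcal S\subset\Pi_{a+\xi+3\eta/2}\big)\ge1-\frac1{J\eta^2}-o(1).
\]
\end{lemma}

\begin{proof}
Write $n=n(a)$. Let $N$ be standard normal, independent of the untilted process $\xi$. Then $\Psi=N/\sqrt J+\xi$ has covariance $b$. By Wick's formula, the sum over matchings in \eqref{eq-mu} equals $\E\prod_i\Psi(x(\gamma_i))\Psi(y(\gamma_i))$.

Factor out $(N^2/J)^n$. The weight $N^{2n}/(2n-1)!!$ turns $N^2$ into a chi-square variable $S$ with $2n+1$ degrees of freedom, and the sign of $N$ can be absorbed in $\xi$. With $\alpha=\sqrt{S/J}$ and $\psi=1+\xi/\alpha$, we obtain the exact identity
\begin{equation}\label{eq-wick}
\mu_n=\E\big[Q_\psi^{\otimes n}\big],\qquad Q_\psi(d\gamma)=J^{-1}\psi(x(\gamma))\psi(y(\gamma))\,Q(d\gamma).
\end{equation}

The measure $Q_\psi$ may be signed. Its mass is $1+\langle\xi,g\xi\rangle/S$. Since $g$ is a contraction on $L^2(\sigma)$, its total variation is
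\[
J^{-1}\langle|\psi|,g|\psi|\rangle\le J^{-1}\|\psi\|_2^2=1+\|\xi\|_2^2/S .
\]
We claim that $(1+\|\xi\|_2^2/S)^n$ is uniformly integrable. For $q\ge0$, the negative moments of $S$ give
\[
\E\Big(1+\frac qS\Big)^n=\sum_{i=0}^n\frac{(q/2)^i}{i!}\prod_{l=n-i+1}^n\frac{2l}{2l-1}.
\]
The product is at most $\prod_{l=1}^i\frac{l+1}{l}=i+1$, and it tends to $1$ for fixed $i$. So the sum is at most $(1+q/2)e^{q/2}$ and tends to $e^{q/2}$. By \eqref{eq-int}, $\E(1+\|\xi\|_2^2/S)^n\to\E e^{\|\xi\|_2^2/2}$. As $S/2n\to1$ in probability, Scheff\'e's lemma proves the claim.

It follows that the event $\{\|\xi\|\ge\alpha\}$ contributes $o(1)$ to \eqref{eq-wick} in total variation. It also follows that the mass of $Q_\psi^{\otimes n}$ converges in $L^1$ to $\exp(\frac12\langle\xi,g\xi\rangle)$. So, up to $o(1)$ in total variation, $\bar\mu_n$ is sampled as follows. Draw $\xi\sim\widetilde\PP$ and $S$ independently. On the event $\psi>0$, take the first $n$ terms of an i.i.d.\ sequence with law proportional to $Q_\psi$.

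Given $\xi$ and $S$, realize $\Pi_{(a\pm\eta)\psi}$ as initial segments of the same sequence. Their lengths are Poisson, with means
\[
\tfrac12(a\pm\eta)^2\big(J+\langle\xi,g\xi\rangle/\alpha^2\big)=n\pm J\eta a\,(1+o_P(1)).
\]
Here we used that $\alpha/a\to1$ in probability. By Chebyshev's inequality, each length falls on the wrong side of $n$ with probability at most $1/(2J\eta^2)+o(1)$. Finally $(a\pm\eta)\psi=a+\xi\pm\eta+o_P(1)$ in the supremum norm, so monotonicity of $\Pi$ completes the coupling.
\end{proof}

\subsection{From cycles to the Brownian path}\label{sec-cycles}
Say that a collection of pieces \emph{covers} $B_j$ if every point of $B_j$ is within Riemannian distance $\ep$ of one of them.

\begin{lemma}\label{lem-cycle}
Let $n=n(a)$ with $a=a_L+O(1)$. The first $n$ pieces of $X$ can be coupled with a sample from $\bar\mu_n$ so that, with probability $1-o(1)$, the two collections cover the same sets $B_j$.
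\end{lemma}

\begin{proof}
Regard \eqref{eq-mu} as a joint law of $\mathfrak m$ and the pieces. A matching links the pieces into cycles, of lengths $n_1,\dots,n_{c(\mathfrak m)}$. Given $\mathfrak m$, the cycles are independent. After reversing some pieces, which (P2) allows, a cycle of length $l$ has law
\[
\frac1{\Tr(gb)^l}\prod_{i\in\mathbb Z/l\mathbb Z}b\big(y(\gamma_i),x(\gamma_{i+1})\big)\,Q(d\gamma_i).
\]
The operator $gb_0$ is trace class, with spectrum in $[0,1)$. This and Doeblin's condition give
\begin{equation}\label{eq-doeblin}
1\le\Tr(gb)^l\le1+Ce^{-cl},\qquad \sup_{x,y}\big|J\,[(bg)^lb](y,x)-1\big|\le Ce^{-cl}.
\end{equation}
So the law of $\mathfrak m$ has density at most $C^{c(\mathfrak m)}$ with respect to the uniform law on matchings. Under the uniform law, $c(\mathfrak m)$ is a sum of independent Bernoulli variables with means $1/(2i-1)$, $i\le n$. Hence
\[
\PP\big(c(\mathfrak m)>\log^2n\big)\le n^{C}e^{-\log^2n}\to0 .
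\]

Fix $\mathfrak m$ with $c(\mathfrak m)\le\log^2n$, and let $n_0=\lceil\log^2n\rceil$. Cut the first $n$ pieces of $X$ into consecutive blocks of lengths $n_1,\dots,n_{c(\mathfrak m)}$. From each block and from each cycle discard the first $n_0$ pieces, or all of them if there are fewer.

By \eqref{eq-chain} and \eqref{eq-doeblin}, in both models the retained pieces have density $(1+O(e^{-cn_0}))^{c(\mathfrak m)}$ with respect to independent stationary runs of the chain \eqref{eq-chain}. So the retained pieces can be made to agree with probability $1-o(1)$.

In either model, given the retained pieces and all endpoints, a discarded piece has law $Q(\cdot\mid x,y)$. If the retained pieces do not cover $B_j$, choose measurably a point of $B_j$ that they leave uncovered. By \eqref{eq-hit}, the discarded pieces come within distance $\ep$ of it with probability $O(\log^4n/L)=o(1)$. Thus, with probability $1-o(1)$, discarding does not change which $B_j$ are covered.
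\end{proof}

\subsection{Proof of Proposition \ref{prop-dec}}
Let $N_t$ be the number of pieces begun by time $t$. We use the following estimate, proved in Section \ref{sec-clock}.

\begin{lemma}\label{lem-clock}
As $a\to\infty$, $\ \PP\big(n(a-\eta)<N_{t(a)}\le n(a+\eta)\big)\ge1-8\delta/\eta^2-o(1)$.
\end{lemma}

Take $a=a_L+z$ and work on this event. The path $X[0,t(a)]$ contains the first $n(a-\eta)$ pieces. For $j\in I'$, its intersection with $K_j$ is contained in the first $n(a+\eta)$ pieces.

Apply Lemmas \ref{lem-cycle}, \ref{lem-mix} and \ref{lem-gff} at the levels $a\pm\eta$, and note that $\PP(|h(\nu)|>\eta)\le\delta/\eta^2$. Up to an error $C\delta/\eta^2+o(1)$, with $C$ absolute, we may therefore bound the covering probability by that for the processes
\[
\Pi_{a_L-2k+\Phi_k(x_j)+z\pm7\eta/2}\quad\text{in }D_j ,
\]
which are independent given $h$. The upper sign, with $j\in I'$, gives an upper bound. The lower sign, with $j\in I$, gives a lower bound.

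In the coordinate $w_j$, the Riemannian $\ep$-ball about a point of $B_j$ contains the concentric disc of radius $e^{-(L-k+\eta)}$. It is contained in the concentric disc of radius $e^{-(L-k-\eta)}$. Since $a_L-2k=a_{L-k\mp\eta}\pm2\eta+o(1)$, the definition \eqref{eq-u} gives \eqref{eq-up} and \eqref{eq-low}. \qed

\section{Excursion time and real time}\label{sec-clock}

\begin{proof}[Proof of Lemma \ref{lem-clock}]
Let $\varphi=G\nu$. This function is Lipschitz and satisfies $\Delta\varphi=2\pi/A-2\pi\nu$. Let $q=\log|w_j|$ on $D_j\setminus\operatorname{int}K_j$, and $q=0$ outside $D$. Then $\Delta q=-2\pi J\nu$ on $M\setminus K$. Hence
\[
\tfrac12\Delta\varphi=\pi/A\ \text{ on }D,\qquad \tfrac12\Delta(\varphi-q/J)=\pi/A\ \text{ on }M\setminus K .
\]
Set $\Xi_t=\varphi(X_t)$ before $X$ is first outside $D$, and also between each entrance to $K$ and the next exit from $D$. At all other times set $\Xi_t=(\varphi-q/J)(X_t)$. The process $\Xi$ is bounded. It jumps by $-1/J$ when a piece begins and is otherwise continuous. By It\^o's formula,
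\[
\Xi_t-\Xi_0=\pi t/A-N_t/J+\mathcal M_t ,
\]
where $\mathcal M$ is a martingale with
\[
d\langle\mathcal M\rangle_t\le2\big(|\nabla\varphi|^2+J^{-2}|\nabla q|^2\one_{D\setminus K}\big)(X_t)\,dt .
\]
We have $\int|\nabla\varphi|^2dv=2\pi\Var h(\nu)$ and $\int_{D\setminus K}|\nabla q|^2dv=2\pi J$. The law of $X_t$ tends to $v/A$ in total variation, so $\limsup_t t^{-1}\E\mathcal M_t^2\le4\pi\delta/A$. At $t=t(a)$ this reads
\[
\limsup_{a\to\infty}\ a^{-2}\,\E\big(N_{t(a)}/J-a^2/2\big)^2\le2\delta .
\]
For large $a$, the event in the lemma contains $\{|N_{t(a)}/J-a^2/2|\le\eta a/2\}$. Chebyshev's inequality concludes the proof.
\end{proof}

\section{The law of large numbers}\label{sec-lln}
This section proves Proposition \ref{prop-lln}. By \eqref{eq-Z} we must show that $\int f\Lambda\,dx=o_P(1)$ uniformly in $F$, where
\[
\Lambda(x)=e^{2k}F(\Phi_k(x))-[F]_k\,Y_k(x)e^{2k-2Y_k(x)} .
\]
This statement is local and is preserved by absolutely continuous changes of law. So we may assume that $f$ is supported in $O=\{|x|\le1/2\}$, and that $h$ is the whole-plane free field with zero average on the unit circle. Its covariance in $\D$ is $-\log|x-y|$.

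For $x\in O$, the process $(h_s(x))_{s\ge1}$ is then a standard Brownian motion observed from time $1$. The field $h(x+e^{-s}\,\cdot)-h_s(x)$ on $\overline\D$ is a copy of $h$, independent of $(h_{s'}(x))_{1\le s'\le s}$. In particular, $\Phi_k(x)^\perp$ has the law of $\chi$ and is independent of $(Y_s(x))_{1\le s\le k}$. With $W$ a standard Brownian motion, Girsanov's theorem gives
\begin{equation}\label{eq-girs}
\E\big[e^{2k-2Y_k(x)}\,\Upsilon(Y_s(x),1\le s\le k)\big]=\E\,\Upsilon(W_s,1\le s\le k)
\end{equation}
for every functional $\Upsilon\ge0$.

\subsection{Barrier estimates}
Let $E_\beta=\{Y_s(x)>-\beta\text{ for all }x\in O,\ s\ge1\}$. The next fact is known (see \cite{Po}); we include a short proof.

\begin{lemma}\label{lem-barrier}
$\PP(E_\beta)\to1$ as $\beta\to\infty$.
\end{lemma}

\begin{proof}
By continuity, a violation with $s\le2$ has vanishing probability. Suppose the first violation has $s\in[n+1,n+2]$, where $n\ge1$. Cover $O$ by $Ce^{2n}$ discs of radius $e^{-n-1}$ with centers in $O$. For one of the centers $x$ we have $\min_{[1,n]}Y_\cdot(x)>-\beta$ and
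\[
\Omega:=\sup\big\{h_s(x')-h_n(x):\ |x'-x|\le e^{-n-1},\ n+1\le s\le n+2\big\}\ge Y_n(x)+\beta .
\]
The variable $\Omega$ is independent of $(Y_s(x))_{s\le n}$ and has a fixed law with Gaussian tails. In particular $\PP(\Omega\ge y)\le Ce^{-3y}$. By \eqref{eq-girs} and the reflection principle, the probability in question is at most
\[
C\,\E\big[e^{2W_n-3(W_n+\beta)};\ \min\nolimits_{[1,n]}W>-\beta\big]\le C(1+\beta)e^{-2\beta}n^{-3/2}.
\]
Now sum over $n$.
\end{proof}

For $1\le m\le k$ let $\GG(x)=\{Y_s(x)\ge s^{1/3}\text{ for all }s\in[m,k]\}$. For fixed $\beta$, uniformly in $x\in O$ and $k\ge m$,
\begin{equation}\label{eq-first}
\begin{aligned}
\E\big[(1+|Y_k(x)|)e^{2k-2Y_k(x)};\,E_\beta\big]&\le C_\beta,\\
\E\big[(1+|Y_k(x)|)e^{2k-2Y_k(x)};\,E_\beta\setminus\GG(x)\big]&\to0\qquad(m\to\infty).
\end{aligned}
\end{equation}
To see this, apply \eqref{eq-girs} and bound $1+|W_k|$ by $(1+\beta)(W_k+\beta+1)$. Weighting $W+\beta+1$ by its final value, on the event that it stays positive, gives a three-dimensional Bessel process. Such a process eventually stays above $s^{1/3}+\beta+1$, by the Dvoretzky--Erd\H os test.

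We use \eqref{eq-first} twice. First, replacing $F(\phi)$ by $F(\phi)\one_{\{\|\phi^\perp\|\le T\}}$ changes $\one_{E_\beta}\int f\Lambda\,dx$ by at most $C_\beta\E[e^{3\|\chi\|};\|\chi\|>T]$ in $L^1$. By Lemma \ref{lem-barrier} we may therefore assume, with a new constant, that
\begin{equation}\label{eq-dom}
F(\phi)\le C(1+|\bar\phi|)e^{-2\bar\phi},\qquad\text{so that}\qquad|\Lambda|\le C(1+|Y_k|)e^{2k-2Y_k}.
\end{equation}
Second, we may then replace $\Lambda$ by $\Lambda_m(x)=\Lambda(x)\one_{\GG(x)}$ with $m$ large. It remains to prove that
\begin{equation}\label{eq-second}
\lim_{m\to\infty}\limsup_{k\to\infty}\ \sup_F\iint_{O\times O}\big|\E[\Lambda_m(x)\Lambda_m(x')]\big|\,dx\,dx'=0 .
\end{equation}

\subsection{Second moment estimate: late branching}
Let $|x-x'|\le2e^{-m}$, and put $j=k\wedge\log(2/|x-x'|)\in[m,k]$. Write $Y=Y(x)$ and $Y'=Y(x')$. If $j<k$, the open discs of radius $e^{-j}$ about $x$ and $x'$ are disjoint. So the increments of $Y$ and $Y'$ after time $j$ are independent of each other and of $(Y_j,Y'_j)$.

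The process $Y_se^{2s-2Y_s}$, stopped when $Y$ hits $0$, is a martingale. Using \eqref{eq-dom}, then $ye^{-2y}\le e^{-y}$, and then \eqref{eq-girs}, we get
\[
\E|\Lambda_m(x)\Lambda_m(x')|\le C\,\E\big[Y_je^{2j-2Y_j}\,Y'_je^{2j-2Y'_j};\ Y_j\wedge Y'_j\ge j^{1/3}\big]\le C\sqrt j\,e^{2j-j^{1/3}} .
\]
These pairs contribute at most $C\int_m^\infty\sqrt j\,e^{-j^{1/3}}dj+C\sqrt k\,e^{-k^{1/3}}$ to \eqref{eq-second}. This vanishes in the iterated limit.

\subsection{Second moment estimate: early branching}
Fix $m$, and fix $x,x'$ with $|x-x'|>2e^{-m}$. Let $\mathcal H$ be generated by the field outside the discs of radius $e^{-m}$ about $x$ and $x'$. Given $\mathcal H$, the variables $\Lambda_m(x)$ and $\Lambda_m(x')$ are independent. By the martingale just used, their conditional means are bounded by $Ce^{2m}$. By dominated convergence, it suffices to show that $\E[\Lambda_m(x)\mid\mathcal H]\to0$ almost surely as $k\to\infty$, uniformly in $F$.

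In the disc about $x$ write $h=h^0+\mathfrak h$. Here $\mathfrak h$ is harmonic and $\mathcal H$-measurable, and $h^0$ is an independent Dirichlet field. The radial and non-radial parts of $h^0$ are independent. So, given $\mathcal H$, the function $\Phi_k(x)^\perp$ is independent of $(Y_s(x))_{s\ge m}$.

Multiply $\mathfrak h-\mathfrak h(x)$ by a cutoff equal to $1$ within distance $e^{-k}$ of $x$ and to $0$ beyond distance $2e^{-k}$. The product has Dirichlet energy $O(e^{-2k})$. By the Cameron--Martin theorem, the conditional law of $\Phi_k(x)^\perp$ is within $o(1)$, in total variation, of its law when $\mathfrak h=0$. Averaging over $\mathfrak h$ shows that the latter is within $o(1)$ of the law of $\chi$.

If $y=Y_m(x)<m^{1/3}$, then $\Lambda_m(x)=0$. Otherwise the preceding remarks, Girsanov's theorem and the Bessel weighting show that $\E[\Lambda_m(x)\mid\mathcal H]$ equals
\[
ye^{2m-2y}\ \E\Big[\frac{1+R_k}{R_k}\widetilde F(R_k)-[F]_k\,;\ R_s\ge s^{1/3}\text{ on }[m,k]\ \Big|\ R_m=y\Big]+o(1).
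\]
On the constraint we may replace $(1+R_k)/R_k$ by $1$. We may also impose the constraint only on $[m,m']$, at a cost that vanishes as $m'\to\infty$, uniformly in $k$ and $F$. Given the path up to time $m'$, the law of $R_k$ approaches in total variation the law of the Bessel process from $0$ at time $k$. Under that law $\widetilde F(R_k)-[F]_k$ has mean zero, by \eqref{eq-br}. This proves \eqref{eq-second}, and with it Proposition \ref{prop-lln}. \qed

\section{Proof of Theorem \ref{theo-set}: from one time to several}\label{sec-set}
By the proof of Theorem \ref{theo-main}, $\overline{U_L(z)}$ converges in law to $U(z)$ for each $z$. To pass to several times we need a hitting estimate.

\begin{lemma}\label{lem-exp}
Fix $\varrho,s>0$. Uniformly over $\varrho$-separated sets $\mathcal N\subset M$ and starting points with $d(x_0,\mathcal N)\ge\varrho$,
\[
\PP\big(d(\mathcal N,X[0,sAL/\pi])>\ep\big)=e^{-s|\mathcal N|}+o(1).
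\]
\end{lemma}

\begin{proof}
Let $n=|\mathcal N|\ge1$, and let $\tau$ be the first time $X$ is within distance $\ep$ of $\mathcal N$. For $\theta>0$ set
\[
\theta'=\frac{\pi\theta}{AL},\qquad\varphi=1+\frac{\theta}{nL}\sum_{x\in\mathcal N}G(\cdot,x).
\]
Then $\frac12\Delta\varphi=\theta'$ off $\mathcal N$, so
\[
\E\big[e^{-\theta'\tau}\varphi(X_\tau)\big]=\varphi(x_0)-\theta'\,\E\int_0^\tau e^{-\theta't}(\varphi-1)(X_t)\,dt .
\]
The right side is $1+O(1/L)$, because $\sup_t\E|G(X_t,x)|\le C_\varrho$. By \eqref{eq-Robin}, $\varphi(X_\tau)=1+\theta/n+O(1/L)$. Hence $\E e^{-\theta'\tau}\to n/(n+\theta)$, and $\pi\tau/(AL)$ is asymptotically exponential with rate $n$.
\end{proof}

Applied to all subsets of $\mathcal N$, the lemma shows that the points of $\mathcal N$ survive independently in the limit.

Fix $z_1<\dots<z_m$ and put $t_i=t(a_L+z_i)$. Let $(U_1,\dots,U_m)$ be a limit point in law of $(\overline{U_L(z_i)})_{i\le m}$. Each $U_i$ is finite and has the law of $U(z_i)$. We must show that, given $U_1,\dots,U_i$, the set $U_{i+1}$ is an independent thinning of $U_i$ with retention probability $e^{-2(z_{i+1}-z_i)}$.

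First we check that $X_{t_i}$ is not near the uncovered set. Given the path up to time $t_i-1$, the point $X_{t_i}$ has a bounded density. Also $U_L(z_i)\subset U_L(z_i-1)$, and the larger set is determined by that path and has a finite limit. Hence
\[
\lim_{\varrho\to0}\limsup_{L\to\infty}\PP\big(d(X_{t_i},U_L(z_i))<\varrho\big)=0 .
\]

Next fix $\varrho$. Choose, measurably at time $t_i$, a $\varrho$-separated and $2\varrho$-dense subset $\mathcal N_L$ of $U_L(z_i)$. Let $\mathcal N_L'=\mathcal N_L\cap U_L(z_{i+1})$, and pass to a joint limit $(U_1,\dots,U_m,\mathcal N,\mathcal N')$. We have $t_{i+1}-t_i\sim2(z_{i+1}-z_i)AL/\pi$. By the Markov property and Lemma \ref{lem-exp}, given $(U_1,\dots,U_i,\mathcal N)$, the set $\mathcal N'$ is a thinning of $\mathcal N$ with the required probability. Moreover $\mathcal N'\subset U_{i+1}$, and $\mathcal N=U_i$ whenever the points of $U_i$ are more than $2\varrho$ apart.

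Letting $\varrho\to0$, we obtain a coupling in which $U_{i+1}$ contains such a thinning of $U_i$. These two sets are finite, and their cardinalities have the same mixed Poisson law. So they coincide almost surely. This proves the first assertion.

For the second, note that $X_{\CC^*_{\ep,M}}$ is within distance $\ep$ of $U_L(z)$ whenever that set is nonempty. Take a long and fine grid $z_1<\dots<z_m$. With probability close to one, the last nonempty $U(z_i)$ has $i<m$ and consists only of the position of the highest atom of $\mathcal P$. Hence $(X_{\CC^*_{\ep,M}},\Theta_L)$ converges in law to that atom, whose law is the one stated. \qed

\section{Proof of Corollary \ref{cor-tail}: the right tail}\label{sec-tail}
We use Wong's tail theorem \cite{Wo} in the following form. Consider a planar Gaussian field whose covariance is $-\log|x-y|$ plus a smooth function. Let
\[
\mu=\lim_{k\to\infty}\sqrt k\,e^{2h_k-2\Var h_k}\,dx
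\]
be its critical chaos in the Seneta--Heyde normalization. Then, for continuous compactly supported $f\ge0$,
\[
t\,\PP(\mu(f)>t)\to(2\pi)^{-1/2}\int f\,dx\qquad(t\to\infty).
\]

In a chart our field $h$ has a covariance of this kind, and $\Var h_k=k-\omega+\rho_M+o(1)$. The derivative normalization is $\sqrt{\pi/2}$ times the Seneta--Heyde one \cite{DRSV2,Po}. So \eqref{eq-Z} gives $Z=\sqrt{\pi/2}\,e^{2\rho_M+2\omega}\mu$. For $f\ge0$ supported in a coordinate disc, it follows that $t\,\PP(Z(f)>t)\to\frac12\int fe^{2\rho_M}dv$. Integrating this tail,
\begin{equation}\label{eq-lap}
\lim_{s\downarrow0}\frac{\E[1-e^{-sZ(f)}]}{s\log(1/s)}=\frac12\int fe^{2\rho_M}\,dv .
\end{equation}

We claim that \eqref{eq-lap} also holds for $f=1$. The upper bound follows from a partition of unity and the subadditivity of $1-e^{-x}$.

For the lower bound, take finitely many $f_i$ with values in $[0,1]$, compactly supported in disjoint coordinate discs, with $\int(1-\sum_if_i)\,dv$ small. On two of these discs, $h$ is the sum of two independent Dirichlet fields and a smooth Gaussian field. The critical mass that a Dirichlet field gives to a compact set has all moments of order less than $1$ \cite{DRSV2}. H\"older's inequality therefore gives $\E(Z(f_i)Z(f_j))^{3/4}<\infty$ for $i\ne j$, and so
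\[
\E\big[(1-e^{-sZ(f_i)})(1-e^{-sZ(f_j)})\big]=O(s^{3/2}).
\]
Bonferroni's inequality and \eqref{eq-lap} give the lower bound, which proves the claim. Now take $s=\kappa e^{-2z}$ and apply Theorem \ref{theo-main}. \qed

\end{document}
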